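\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.14in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}\newcommand{\bE}{\mathbb E}\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\ee}{\mathrm e}\newcommand{\ii}{\mathrm i}
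\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dis}{dis}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\ev}{ev}

\title{Amalgamation of Connes-embeddable von Neumann Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Farah, Goldbring, Hart and Sherman asked whether two Connes-embeddable tracial von Neumann algebras can always be glued along a common subalgebra inside a third embeddable algebra. We show that they cannot: an embeddable algebra with a computable presentation is an amalgamation base if and only if it is amenable. The main step is a test for an arbitrary computable sequence of matrix tuples. Finitely many moment conditions, in auxiliary variables, force a tuple to be close to a direct sum of terms of the sequence, with an error independent of the dimension. As consequences, the hyperfinite factor is the only computable existentially closed embeddable factor, and the Biane--Voiculescu distance restricted to embeddable couplings violates the triangle inequality.
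\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and motivation}

Gluing two probability spaces along a common random variable is a basic operation in probability. For tracial von Neumann algebras it is carried out by the amalgamated free product, and this is how Biane and Voiculescu \cite{BV} proved the triangle inequality for their Wasserstein distance. The algebras that describe limits of matrices are the \emph{Connes-embeddable} ones \cite{Connes}, which form a strictly smaller class by Ji--Natarajan--Vidick--Wright--Yuen \cite{MIP}. One would like to know when gluing is possible without leaving this class. An algebra over which it is always possible is called an \emph{amalgamation base}.

Brown--Dykema--Jung \cite{BDJ} proved that free products with amalgamation over an amenable algebra preserve embeddability, so amenable algebras are amalgamation bases. Farah--Goldbring--Hart--Sherman \cite[\S 4]{FGHS} showed that existentially closed embeddable factors are amalgamation bases too. They asked whether every embeddable algebra is one \cite[Question 4.4]{FGHS}.

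Recently, Alekseev--Liu--Thom \cite{ALT} proved that the commutant of a Kazhdan group in a matrix ultraproduct is an ultraproduct of subalgebras. Together with a construction of Thom \cite{Thom}, this gives residually finite Kazhdan groups $H<G$ for which $L(G)*_{L(H)}L(G)$ is not embeddable. That argument needs a Kazhdan group inside the common subalgebra. Its conclusion concerns the free amalgam only, since two copies of $L(G)$ can always be glued by identifying them.

We answer the question of \cite{FGHS} in the negative, and we determine the amalgamation bases among all algebras whose moments can be computed by an algorithm. They are exactly the amenable ones. No rigidity of the common subalgebra is assumed, so the result applies, for instance, to free group factors.

\subsection{Amalgamation in the multimatrix and von Neumann algebraic settings}

Suppose that $\cA$ is generated by a tuple $u$ of unitaries. A sequence of matrix tuples $U$ whose moments converge to those of $u$ is a matrix model for $\cA$. An embeddable extension $\cB=\mathrm W^*(u,z)$ singles out those models $U$ that can be completed to a model $(U,Z)$ for $\cB$. Two extensions have an embeddable amalgam precisely when some model $U$ can be completed in both ways.

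By a theorem of Jung \cite{Jung}, a non-amenable algebra has models that are far from being unitarily conjugate. Such models have the same limiting moments, and the difficulty is to tell them apart by the existence of a completion $Z$. We show that this can be done in great generality. Given any computable sequence $X^{(1)},X^{(2)},\dots$ of matrix tuples, there are finitely many conditions
\[
\tau(p(U,Z))=0,\qquad p\in\cP,
\]
with two properties. An amplification of each $X^{(k)}$ can be completed so as to satisfy them to any accuracy. Conversely, in every approximate solution, $U$ is close to a direct sum of the $X^{(k)}$.

If $\cA$ is computable and non-amenable, we can generate a model in which each $X^{(k)}$ is nearly uncorrelated with all its predecessors, however they are conjugated. The odd terms then give one extension of $\cA$, the even terms give another, and no model can be completed in both ways.

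\subsection{Overview of results and organization}

Background is collected in \S\ref{sec:prelim}. In \S\ref{sec:numbers} we attach an exact rational-valued measurement to every approximate representation of a certain Kazhdan group. We then show that any computably enumerable relation between such measurements can be enforced by finitely many polynomial relations. In \S\ref{sec:test} we use this to construct the test described above (Theorem \ref{thm:test}). The characterization of computable amalgamation bases is Theorem \ref{thm:main} in \S\ref{sec:main}. In \S\ref{sec:examples} we treat group algebras, existentially closed factors and the Wasserstein distance, and we explain why computability cannot be omitted. The appendix contains the most technical proof needed in \S\ref{sec:numbers}.

Our method is closest to the proof of $\mathrm{MIP}^*=\mathrm{RE}$ by Fu--Qin--Xu--Yao \cite{FQXY}. Three ideas are theirs: obtaining a commutative algebra from the center of a Kazhdan group, verifying a computation through exact rational arithmetic and Diophantine equations, and recognizing integers $y$ by the rationality of $2^y$. Their theorems concern the value of a game, whereas we need to determine an arbitrary non-commuting tuple. Exact structure is also recovered from approximate representations in the recent stability theorems for higher rank lattices (see \cite{Perm} and the work of Dogon described there), which we do not use. The only recent deep result on which our proofs depend is Theorem \ref{thm:ALT}.

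\section{Preliminaries}\label{sec:prelim}

\subsection{Von Neumann algebras and matrix ultraproducts}

All von Neumann algebras carry a faithful normal tracial state $\tau$, and embeddings are unital and trace-preserving. Apart from ultraproducts and their subalgebras, they have separable predual. On $M_N=M_N(\bC)$ we use $\tau=N^{-1}\Tr$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $\tau$.

We write $\cQ=\prod_\cU M_{N_i}$ for a tracial matrix ultraproduct. Limits in $i$, and the symbol $o(1)$, are taken along $\cU$. An algebra is \emph{embeddable} if it embeds into some $\cQ$.

\begin{definition}
An embeddable algebra $\cA$ is an \emph{amalgamation base} if, for any embeddable $\cB_1,\cB_2\supseteq\cA$, there are embeddings of $\cB_1$ and $\cB_2$ into a common embeddable algebra which agree on $\cA$.

An algebra is \emph{computable} if it is generated by unitaries $u_1,u_2,\dots$ such that an algorithm, given a word $w$ in the $u_j,u_j^*$ and an integer $k$, computes $\tau(w)$ to within $1/k$.
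\end{definition}

Commutants of subsets of $\cQ$ are taken inside $\cQ$. A subalgebra is \emph{internal} if it is the ultraproduct $[B_i]$ of unital $*$-subalgebras $B_i\subseteq M_{N_i}$. The conditional expectations onto the $B_i$ then induce the one onto $[B_i]$. Averaging over the unitary groups of the $B_i$ gives
\begin{equation}\label{eq:internal}
[B_i]'=[B_i'],\qquad Z([B_i])=[Z(B_i)];
\end{equation}
see \cite[Lemma 2.1]{AT}.

\begin{theorem}[{\cite[Theorem B]{ALT}}]\label{thm:ALT}
If $\Gamma$ has property \textup{(T)} and $\sigma:\Gamma\to U(\cQ)$ is a homomorphism, then $\sigma(\Gamma)'$ is internal.
\end{theorem}

\subsection{Observables}

A \emph{measurement} in $M_N$ with values in a set $Y$ is a family $p=(p_y)_{y\in Y}$ of projections with sum $1$. Its law is $y\mapsto\tau(p_y)$. For $\varphi:Y\to\bC$ put $\varphi(p)=\sum_y\varphi(y)p_y$. If $q$ is another measurement, then $\tau(p_yq_{y'})$ is a coupling of the two laws, whether or not $p$ and $q$ commute. Set
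\[
\dis(p,q)=1-\sum_y\tau(p_yq_y)=\frac12\sum_y\|p_y-q_y\|_2^2 .
\]
The identity $p_y-q_y=p_y(p_y-q_y)+(p_y-q_y)q_y$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:L1}
\sum_y\|p_y-q_y\|_1\le2\sqrt{2\dis(p,q)}.
\end{equation}
We also have
\begin{equation}\label{eq:phi}
\|\varphi(p)-\varphi(q)\|_2^2=\sum_{y,y'}|\varphi(y)-\varphi(y')|^2\,\tau(p_yq_{y'}).
\end{equation}
For unimodular $\varphi$ this is at most $4\dis(p,q)$. Its average over $\varphi$ with independent uniform values is $2\dis(p,q)$.

An \emph{observable} in $\cQ$ is a sequence of measurements in $M_{N_i}$, where two sequences are identified if $\dis\to0$. By \eqref{eq:phi}, it determines and is determined by the elements $\varphi(p)\in\cQ$, where $\varphi=(\varphi_i)$ runs over \emph{sequences} of unimodular functions. Observables can be conjugated by unitaries of $\cQ$ and pushed forward by maps on $Y$. Their laws are defined up to $o(1)$ in $\ell^1(Y)$. An event holds \emph{almost surely} if its probability tends to $1$.

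Write $\ee(\theta)=\exp(2\pi\ii\theta)$. If $Y=\widehat W=\operatorname{Hom}(W,\bR/\bZ)$ for a lattice $W$, an observable is already determined by the functions $\varphi_i(y)=\ee(y(w_i))$ with $w_i\in W$. To see this, average \eqref{eq:phi} over large boxes in $W$.

An observable $p$ \emph{lies in} a subalgebra if all the $\varphi(p)$ do. Two observables \emph{commute} if the corresponding elements commute.

\begin{lemma}\label{lem:obs}
\begin{enumerate}
\item An observable lying in $[B_i]$ can be represented by measurements in $B_i$.
\item Finitely many pairwise commuting observables have commuting representatives. The resulting joint observable does not depend on this choice.
\end{enumerate}
\end{lemma}

\begin{proof}
We use de la Salle's theorem \cite{dlS}: if positive elements $a_y$ of a tracial von Neumann algebra have sum $1$ and $\sum\tau(a_y^2)>1-\epsilon$, then that algebra contains projections $q_y$ with sum $1$ and $\sum\|a_y-q_y\|_2^2<9\epsilon$.

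(1) Averaging over $\varphi$ gives $\sum_y\|p_y-E_{B_i}p_y\|_2^2\to0$. Apply the theorem to $a_y=E_{B_i}p_y$.

(2) Suppose that $p^1,\dots,p^{r-1}$ already have commuting representatives. The expectation onto the commutant of $p^j$ is an average of conjugations by unitaries $\psi(p^j)$, so it fixes each $\varphi(p^r)\in\cQ$. The product of these expectations is the expectation onto the joint commutant. Hence (1) applies to $p^r$. For uniqueness, average \eqref{eq:phi} over products $\varphi_1(y_1)\cdots\varphi_r(y_r)$ of independent random functions.
\end{proof}

\subsection{Block triangular Kazhdan groups}

For $n\ge4$, let $\Theta_n$ be the group of block upper triangular integer matrices with diagonal blocks
\[
1,\quad\SL_n(\bZ),\quad1,\quad\SL_3(\bZ),\quad1 .
\]
Label the first $n+2$ basis vectors $b_0,b_1,\dots,b_n,b_*$. Let $W$ be their integer span, and let $V$ be the span of $b_0,\dots,b_n$. We use the following notation.
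\begin{itemize}
\item $\Lambda<\Theta_n$ is the upper left corner acting on $W$. The kernel of the projection $\Theta_n\to\Lambda$ is $\Delta$, so $\Theta_n=\Delta\rtimes\Lambda$.
\item $H<\Lambda$ is the upper left corner acting on $V$, and $H_1<H$ is the stabilizer of $b_1$.
\item For $a\in V$, the element $t_a\in\Lambda$ fixes $V$ and sends $b_*$ to $b_*+a$. Thus $\Lambda=t_V\rtimes H$.
\item For $w\in W$, the element $f_w\in\Delta$ is the identity matrix with $w$ added to its last column.
\end{itemize}
The $f_w$ are central in $\Delta$, and $gf_wg^{-1}=f_{gw}$ for $g\in\Lambda$. In particular $f_{b_0}$ is central in $\Theta_n$. The group $\Theta_n$ is finitely presented, being an extension of $\SL_n(\bZ)\times\SL_3(\bZ)$ by a finitely generated nilpotent group.

\begin{lemma}\label{lem:T}
The groups $\Theta_n$, $\Delta$, $\Lambda$, $H$ and $t_V\rtimes H_1$ have property \textup{(T)}.
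\end{lemma}

\begin{proof}
Each is a block triangular group whose diagonal blocks alternate between identity matrices and groups $\SL_k(\bZ)$ with $k\ge3$. Consider an elementary matrix $E_{ab}(m)$ above the diagonal blocks. If $a$ or $b$ belongs to an $\SL_k$ block, it lies in a copy of $\bZ^k\rtimes\SL_k(\bZ)$, which has property (T) \cite{BHV}. Otherwise it equals $[E_{ac}(m),E_{cb}(1)]$ for an index $c$ in such a block. So each group is a product of finitely many Kazhdan subgroups. An almost invariant unit vector is therefore uniformly almost fixed by the whole group, and hence is close to an invariant vector.
\end{proof}

\section{Rational numbers in matrix ultraproducts}\label{sec:numbers}

\subsection{Numbers and their values}

A unitary in $\cQ$ determines the eigenvalues of its representatives only up to $o(1)$. Within a representation of $\Theta_n$, we will see that the eigenvalues of $f_{b_0}$ can be recovered exactly.

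\begin{definition}
A \emph{lift} of a homomorphism $\sigma:\Theta_n\to U(\cQ)$ is a $\widehat W$-valued observable $\chi$ such that
\begin{enumerate}
\item[(L1)] $\ee(\chi(w))=\sigma(f_w)$ for every fixed $w\in W$;
\item[(L2)] $\sigma(g)\,\ee(\chi(w))\,\sigma(g)^*=\ee(\chi(gw))$ for every $g\in\Lambda$ and every \emph{sequence} $w=(w_i)$ in $W$.
\end{enumerate}
\end{definition}

Condition (L2) says that $\sigma(g)\chi\sigma(g)^*=\chi\circ g$ as observables. It suffices to check both conditions on generators of $W$ and $\Lambda$, respectively. The following is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:lift}
Every homomorphism $\sigma:\Theta_n\to U(\cQ)$ has a lift lying in $\sigma(\Theta_n)''$.
\end{proposition}

We will use one consequence of property (T) repeatedly. Suppose that $\mu_i$ are discrete probability measures on $\Lambda$-sets and $\|g\mu_i-\mu_i\|_{\ell^1}\to0$ for each $g$. Then $\mu_i$ is within $o(1)$ in $\ell^1$ of a $\Lambda$-invariant discrete probability measure. This follows by projecting $\sqrt{\mu_i}\in\ell^2$ onto the invariant vectors.

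\begin{lemma}\label{lem:unique}
The observable $\chi(b_0)$ is the same for all lifts $\chi$ of $\sigma$, and it belongs to $\bQ/\bZ$ almost surely.
\end{lemma}

\begin{proof}
First let $y\in\widehat W$ be random with an invariant discrete law. Then $y$ has a finite orbit. The element $t_a$ preserves $y|_V$ and adds $y(a)$ to $y(b_*)$. Hence the group $y(V)$ is finite, and the conditional law of $y(b_*)$ given $y|_V$ is invariant under translation by $y(V)$. It follows that
\begin{equation}\label{eq:bias}
|\bE\,\ee(y(b_*))|\le\mathbb P(y|_V=0).
\end{equation}
The law of a lift is almost invariant by (L2), so the finiteness of $y(V)$ proves rationality.

Now let two lifts be represented by $p$ and $p'$, and sample $(y,y')$ from $\tau(p_yp'_{y'})$. This measure is unchanged if $p$ and $p'$ are conjugated by the same unitary. By (L2) and \eqref{eq:L1}, it is almost invariant under the diagonal action of $\Lambda$. So the law of $y-y'$ is almost invariant. By (L1),
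\[
\bE\,\ee\big((y-y')(b_*)\big)\to\tau\big(\sigma(f_{b_*})\sigma(f_{b_*})^*\big)=1 .
\]
Thus \eqref{eq:bias} shows that $y(b_0)=y'(b_0)$ with probability tending to $1$. This is the required equality of observables.
\end{proof}

\begin{definition}
A \emph{number} is a unitary representation $\sigma$ of $\Theta_4$. If it takes values in $\cQ$, its \emph{value} is the observable $\val\sigma=\chi(b_0)$.

An \emph{exact number} is a finite-dimensional representation factoring through the reduction of $\Theta_4$ modulo some $M$. Its value is the spectral measurement of $\sigma(f_{b_0})$, regarded as $\bQ/\bZ$-valued.
\end{definition}

Any measurement $p$ with values in $M^{-1}\bZ/\bZ$ can be \emph{encoded} as the exact number $\sum_\theta p_\theta\otimes\pi_\theta$. Here $\pi_\theta$ is induced, modulo $M$, from the central character $f_{b_0}\mapsto\ee(\theta)$. Each encoding will use a new tensor factor. It then commutes with every previously defined operator that commutes with $p$.

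\subsection{Properties of the value}

For $c\in\bZ$, multiplying the entries of the last column above the diagonal by $c$ is an endomorphism of $\Theta_4$. Let $\sigma^{(c)}$ be its composition with $\sigma$.

\begin{lemma}\label{lem:rules}
The values of numbers in $\cQ$ have the following properties.
\begin{enumerate}
\item $\val\sigma$ lies in $\sigma(\Theta_4)''$, and $\ee(\val\sigma)=\sigma(f_{b_0})$. Commuting numbers have commuting values.
\item $\val(z\sigma z^*)=z(\val\sigma)z^*$ for every unitary $z\in\cQ$.
\item If $q\neq0$ is a projection commuting with $\sigma$, then the value of $q\sigma$ in the matrix ultraproduct $q\cQ q$ is the compression of $\val\sigma$.
\item If $\sigma_1,\dots,\sigma_r$ commute, then $\prod_j\sigma_j^{(c_j)}$ is a number with value $\sum_jc_j\val\sigma_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose lifts in the bicommutants. This gives (1). The conjugate of a lift, its compression by $q$, and $\sum c_j\chi_j$ are lifts of the numbers in (2), (3) and (4). For the last of these, note that $\chi_j$ commutes with $\sigma_k$ when $k\ne j$. Lemma \ref{lem:unique} identifies the values.
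\end{proof}

The relation $\sigma(f_{b_0})=1$ only says that the value is close to zero. We next force it to equal zero.

\begin{lemma}\label{lem:zero}
Consider the following relations between numbers $\sigma$ and $\rho$, where $w$ and $g$ run over generators of $W$ and $\Lambda$:
\begin{equation}\label{eq:zero}
\rho(f_w)=\sigma(f_w),\qquad\rho(g)\sigma(g)^*\text{ commutes with }\sigma,\qquad\rho(t_{b_0})\text{ commutes with }\rho .
\end{equation}
If they hold in $\cQ$, then $\val\sigma=0$ almost surely. Conversely, an exact number with value $0$ satisfies them for some $\rho$, after amplification.
\end{lemma}

\begin{proof}
By the first two relations, a lift of $\sigma$ lying in $\sigma(\Theta_4)''$ is also a lift of $\rho$. So $\val\sigma=\val\rho$. Let $\chi$ be a lift of $\rho$ lying in $\rho(\Theta_4)''$. It commutes with $\rho(t_{b_0})$, so (L2) gives $\chi(b_*)=\chi(b_*)+\chi(b_0)$ almost surely.

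For the converse, work modulo $M$. Let $K$ be generated by the elementary matrices in the first row and the last four columns. This subgroup is normal, and $t_{b_0}$ is central in $\Theta_4/K$. Moreover $K\cap f_W\Lambda$ is generated by $f_{b_0}$. Hence $\sigma|_{f_W\Lambda}$ descends to a subgroup of $\Theta_4/K$. Let $\rho$ be the induced representation.

As coset representatives, take the elements $h\in\Delta/K$ whose last column has zero $W$-component. Conjugation by $\Lambda$ permutes them. Therefore
\[
\rho(f_w)(h\otimes\xi)=h\otimes\sigma(f_w)\xi,\qquad\rho(g)(h\otimes\xi)=ghg^{-1}\otimes\sigma(g)\xi ,
\]
and \eqref{eq:zero} holds for $1\otimes\sigma$.
\end{proof}

A representation $\sigma$ of $\Theta_5$ supplies a uniformly random index. It restricts to two numbers. The number $\sigma^0$ is obtained by omitting the coordinate $b_1$. The number $\sigma^1$ is obtained by omitting $b_0$ and passing to the stabilizer of $b_1$, which then plays the role of $b_0$. A lift $\chi$ of $\sigma$ restricts to lifts of both, so $\val\sigma^0=\chi(b_0)$ and $\val\sigma^1=\chi(b_1)$.

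\begin{lemma}\label{lem:address}
Let $\sigma:\Theta_5\to U(\cQ)$ be a homomorphism, write $\sigma(\Theta_5)''=[I_i]$, and represent a lift $\chi$ in $I_i$. For $M\ge2$ and $0\le j<M$, let $P_{M,j}\in I_i$ be the projection of the event
\[
\chi(b_0)=1/M,\qquad\chi(b_1)\in[j/M,(j+1)/M),
\]
and put $P_M=\sum_jP_{M,j}$. Then for uniformly bounded $B_{M,j}\in I_i'$,
\[
\sum_{M,j}\tau(P_{M,j}B_{M,j})=\sum_{M,j}\frac1M\,\tau(P_MB_{M,j})+o(1).
\]
\end{lemma}

\begin{proof}
Let $(z_s)$ be the minimal central projections of $I_i$. The joint law of $(s,\chi)$ is almost invariant under $\Lambda$, acting trivially on $s$. It is therefore close to an invariant law. Since $\Lambda$ contains the transvection $b_1\mapsto b_1+b_0$, we obtain
\[
\sum_{s,M,j}\big|\tau(z_sP_{M,j})-M^{-1}\tau(z_sP_M)\big|\to0 .
\]
Now use $\tau(z_sPB)=\tau(z_sP)\tau(z_sB)/\tau(z_s)$, valid for $P\in I_i$ and $B\in I_i'$.
\end{proof}

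\subsection{Arithmetic}

The next lemma is purely classical. A \emph{constraint system} on a random vector $\theta\in(\bQ/\bZ)^m$ is a finite list of conditions of three kinds:
\begin{enumerate}
\item[(a)] $\theta$ solves at least one of finitely many given systems of homogeneous linear equations with integer coefficients;
\item[(b)] a given coordinate lies in a given closed arc, which may be a point;
\item[(c)] two given lists of coordinates have the same law.
\end{enumerate}
An \emph{exact solution} satisfies these conditions and takes finitely many values, with rational probabilities. An \emph{asymptotic solution} is a sequence of finitely valued random vectors for which (a) holds almost surely, the distance to the arc in (b) tends to $0$ in probability, and the laws in (c) differ by $o(1)$ in $\ell^1$.

\begin{lemma}\label{lem:arith}
Let $R\subseteq(\bQ/\bZ)^r$ be computably enumerable. There is a constraint system such that every point of $R$, placed in the first $r$ coordinates, extends to an exact solution, and such that in every asymptotic solution the first $r$ coordinates lie in $R$ almost surely.
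\end{lemma}

\begin{proof}
Mixtures of exact solutions with rational weights are exact solutions. So auxiliary variables may be constructed conditionally on the variables already present.

\textbf{Step 1: Collinearity.} Let $p,q$ be random elements of a subgroup $G\subseteq\bR^2$. Require $v_1,\dots,v_4\in G$ such that
\begin{equation}\label{eq:collinear}
\begin{gathered}
v_3-v_1-v_2\in\{0,\pm p\},\qquad v_4-v_1-q\in\{0,\pm p\},\\
(p,v_1,v_2)\sim(p,v_2,v_1)\sim(p,v_1,v_3),\qquad(p,v_4)\sim(p,v_1),
\end{gathered}
\end{equation}
where $\sim$ denotes equality in law.

Suppose $p=Mw$ and $q=kw$, with $w\in G$, $M\ge1$ and $|k|\le M$. Then \eqref{eq:collinear} is solved by $v_j=k_jw$, where $k_1,k_2$ are independent and uniform in $\{0,\dots,M-1\}$, and $k_3,k_4$ are the residues of $k_1+k_2$ and $k_1+k$ modulo $M$.

Conversely, suppose \eqref{eq:collinear} holds asymptotically, and set $E_j=\det(p,v_j)$. Almost surely $E_3=E_1+E_2$ and $E_4=E_1+\det(p,q)$. The law of $(E_1,E_2)$ is thus almost invariant in total variation under the flip and the shear, which generate $\mathrm{GL}_2(\bZ)$. Restrict this law to $\bR^2\setminus\{0\}$ and project it to the projective line. The weak limit is an invariant finite measure, and so it is zero. Hence $E_1=0$ and $E_4=0$ almost surely, which gives $\det(p,q)=0$ almost surely.

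\textbf{Step 2: Polynomial equations.} A \emph{bounded variable} is a coordinate $\theta$ confined to the arc $[-\frac1{10},\frac1{10}]$. We identify it with the rational number $10\hat\theta$, where $\hat\theta\in(-\frac12,\frac12]$ represents $\theta$. Consider a linear equation between bounded variables whose coefficients have absolute sum at most $4$. If it holds modulo $1$ in an asymptotic solution, then almost surely it holds in $\bQ$. The constant $1$ is specified by $10\theta=0$ together with the arc $\{\frac1{10}\}$.

Step 1, with $G=\bQ^2$, $p=(1,a)$ and $q=(b,c)$, enforces $c=ab$. It has an exact solution in bounded variables whenever $a,b\in[-1,1]$ and $c=ab$. Products and the operations $(a\pm b)/2$ compute a positive multiple of any integer polynomial without leaving $[-1,1]$. So we can enforce any polynomial equation over $\bQ$ between bounded variables.

\textbf{Step 3: Rational variables.} To enforce $c\ne0$, require bounded variables $x,y$ with $x\in[\frac12,1]$ and
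\[
x^2-2y^2=(c/2)^2 .
\]
For $c=0$ this has no rational solution with $x\ne0$. For rational $c$ with $0<|c|\le1$, the conic has a rational point. Its rational points are therefore dense, and a solution exists.

We now represent arbitrary rationals as quotients $a/c$ of bounded variables with $c\ne0$. In exact solutions we use one fixed representation for each rational. Clearing denominators, we can enforce polynomial equations between rational variables. Finite conjunctions and disjunctions of such equations are again polynomial equations. Positivity can be enforced, since a rational is positive exactly when it is an invertible sum of four squares.

\textbf{Step 4: Integers.} Let $G=\{(x,\log y):x\in\bQ,\ y\in\bQ_{>0}\}$, with $(x,\log y)$ recorded by the rational variables $x,y$. The first line of \eqref{eq:collinear} is polynomial in these variables. Impose \eqref{eq:collinear} with $p=(m,\log b)$ and $q=(1,\log2)$, and require $m>0$. In an asymptotic solution $2^m=b$ is rational, so $m$ is an integer almost surely. Every positive integer $m$ gives an exact solution, with $w=q$ and $M=m$.

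\textbf{Step 5: Conclusion.} Impose $\theta_j=10\theta_j'$ with $\theta_j'$ a bounded variable, and require this variable to equal $a_j/c_j$ for positive integers $a_j,c_j$. Then $\theta_j=a_j/c_j$ modulo $1$. The set of $(a_j,c_j)_{j\le r}$ representing a point of $R$ is computably enumerable. By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, it is a projection of the set of positive integer zeros of an integer polynomial. Steps 3 and 4 enforce this condition.
\end{proof}

\begin{proposition}\label{prop:ce}
Let $R\subseteq(\bQ/\bZ)^r$ be computably enumerable. There are finitely many $*$-polynomial relations, between the generators of $r$ commuting numbers and finitely many auxiliary unitaries, with the following properties.
\begin{enumerate}
\item In every solution in a matrix ultraproduct, the joint value lies in $R$ almost surely.
\item Any commuting exact numbers whose joint values lie in $R$ extend to a solution after amplification.
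\end{enumerate}
\end{proposition}

\begin{proof}
Take the system of Lemma \ref{lem:arith}, and introduce commuting numbers for all its coordinates. For (2), adjoin a tensor factor to supply the randomness of the exact solutions, and encode the new coordinates. It remains to express each kind of constraint by relations.

For (a), introduce projections with sum $1$, one for each linear system, commuting with the numbers. We take them to be the spectral projections of an auxiliary unitary of finite order. In each corner, impose \eqref{eq:zero} on the linear combinations occurring in that system. This means that the auxiliary unitaries commute with the projection and that the relations are multiplied by it. Lemmas \ref{lem:rules} and \ref{lem:zero} give both directions.

For (b), write the arc as $\{\theta:\operatorname{Re}(\zeta\ee(\theta))\ge c\}$ with $|\zeta|=1$. Impose $\operatorname{Re}(\zeta\sigma(f_{b_0}))=c+(1-c)(\operatorname{Re}z)^2$ for an auxiliary unitary $z$.

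For (c), introduce new lists of numbers $(\rho_j)$ and $(\rho_j')$, commuting with each other and with the given numbers. Use (a) to make their values equal to the two lists of coordinates. Require a unitary $z$ with $z\rho_jz^*=\rho_j'$ for all $j$. By Lemma \ref{lem:rules}(2), the two joint laws then agree up to $o(1)$. Conversely, encodings with a common modulus of two equidistributed lists have the same character as representations of a power of $\Theta_4$. So they are conjugate.
\end{proof}

\section{A test for computable sequences of matrix tuples}\label{sec:test}

\begin{theorem}\label{thm:test}
Let $(X^{(k)})_{k\ge1}$ be a computable sequence of $d$-tuples of unitary matrices with entries in $\bQ[\ii]$. There are $m\in\bN$ and a finite set $\cP$ of $*$-polynomials in $d+m$ variables with the following properties.
\begin{enumerate}
\item For every $k$ and $\delta>0$, there are $l\in\bN$ and an $m$-tuple $Z$ of unitaries such that $|\tau(p(X^{(k)}\otimes1_l,Z))|<\delta$ for all $p\in\cP$.
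\item For every $\epsilon>0$ there is $\delta>0$ such that the following holds for all $N$. If $(U,Z)\in U(N)^{d+m}$ and $|\tau(p(U,Z))|<\delta$ for all $p\in\cP$, then there are a direct sum $X$ of terms of the sequence, with repetitions allowed and of size $N'\le(1+\epsilon)N$, and a partial isometry $J:\bC^{N'}\to\bC^N$ such that
\[
\|U_j-JX_jJ^*\|_2\le\epsilon,\qquad j=1,\dots,d .
\]
\end{enumerate}
\end{theorem}

We first give a test for a single tuple, with many unknowns but with constants independent of the tuple. We then carry out all these tests with finitely many unknowns.

\subsection{A Gaussian test}

Let $g,h\in M_n$ be independent, with independent complex Gaussian entries of variance $1/n$. Let $\omega$ be an independent uniformly random signed permutation matrix. Fix $X\in U(n)^d$ and $U\in U(N)^d$. For a measurable map $\Phi:M_n\to M_N$ with $\|\Phi(\cdot)\|\le3$, and unitaries $\Psi(\omega)\in U(N)$, consider the expressions
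\begin{equation}\label{eq:tests}
\begin{gathered}
\Phi(g)+\Phi(h)-\sqrt2\,\Phi\big((g+h)/\sqrt2\big),\qquad\Phi(\ii g)-\ii\Phi(g),\\
\Phi(\omega g)-\Psi(\omega)\Phi(g),\qquad\Phi(X_jg)-U_j\Phi(g)\quad(j\le d).
\end{gathered}
\end{equation}
The \emph{defect} is the sum of their expected squared $2$-norms and the quantity
\begin{equation}\label{eq:moment}
\bE\,\tau\big(\Phi(g)\Phi(g)^*\Phi(h)\Phi(h)^*-2\Phi(g)\Phi(g)^*+1\big)=\big\|\bE\,\Phi(g)\Phi(g)^*-1\big\|_2^2 .
\end{equation}
The proof below uses an averaging argument in the style of Gowers--Hatami \cite{GH}.

\begin{lemma}\label{lem:gauss}
If the defect is at most $\delta\le1$, then there are $l\ge0$ with $nl\le(1+C\delta)N$ and a partial isometry $J:\bC^n\otimes\bC^l\to\bC^N$ such that $\|U_j-J(X_j\otimes1)J^*\|_2\le C\sqrt\delta$ for all $j$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Normalize all Hilbert--Schmidt norms by $N^{-1/2}$, and write $\approx$ for equality up to $O(\sqrt\delta)$.

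Expand $\Phi=\sum_s\Phi_s$ by Hermite degree. Conditioning the first expression in \eqref{eq:tests} on $(g+h)/\sqrt2$ gives $\sum_s(2^{1-s/2}-\sqrt2)\Phi_s\approx0$ in mean square. The coefficients are bounded away from zero for $s\ne1$, so $\Phi\approx\Phi_1$. By the second expression, $\Phi$ is also close to the complex-linear part of $\Phi_1$.

Define $S_0:L^2(M_n;\bC^N)\to\bC^N$ by $S_0\xi=\bE[\Phi(g)\xi(g)]$. Then $\|S_0\|\le3$ and $S_0S_0^*=\bE\,\Phi\Phi^*$. Let $S$ be the restriction of $S_0$ to the conjugate-linear functions. By the previous paragraph and \eqref{eq:moment}, $SS^*\approx1$.

The domain of $S$ is spanned by the functions $g\mapsto\Tr(g^*a)\eta$ with $a\in M_n$ and $\eta\in\bC^N$. Identify it with $\bC^n\otimes\bC^{nN}$ so that $\xi\mapsto\xi(u^{-1}\,\cdot)$ becomes $u\otimes1$ for $u\in U(n)$. The second line of \eqref{eq:tests} gives
\[
S(X_j\otimes1)\approx U_jS,\qquad S(\omega\otimes1)\approx\Psi(\omega)S\ \text{ in mean square over }\omega .
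\]
The signed permutations act irreducibly on $\bC^n$. Averaging over $\omega$ therefore yields $S^*S\approx1\otimes b$ with $0\le b\le9$. Also $(S^*S)^2\approx S^*S$. Since $|x-1_{[1/2,\infty)}(x)|\le2|x^2-x|$ for $x\geq0$, we get $S^*S\approx1\otimes q$ for a projection $q$. Let $l$ be its rank.

Put $S_1=S(1\otimes q)$. Then $S\approx SS^*S\approx S_1$, so $S_1^*S_1\approx1\otimes q$ and $S_1S_1^*\approx1$. Regard $S_1$ as an operator on $\bC^n\otimes\bC^l$, and let $J$ be its polar part. Then $J\approx S_1$, and the kernel and cokernel of $J$ have dimension $O(\delta)N$. Finally, $U_j\approx U_jJJ^*\approx J(X_j\otimes1)J^*$.
\end{proof}

\subsection{Storing a table of unitaries}

A single measurement can store a whole commuting family of unitaries. The next lemma shows that two measurements suffice for an arbitrary family.

\begin{lemma}\label{lem:table}
Let $T(0),\dots,T(L-1)\in U(n)$ have finite order. There are two families $(A_q)$ and $(B_q)$ of finite order unitaries on $(\bC^n)^{\otimes L}$, each of them commutative, such that $T(q)\otimes1=A_q^*B_qA_q$ for all $q$.
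\end{lemma}

\begin{proof}
Number the tensor factors from $0$. Let $B_q$ act as $T(q)$ on factor $q$, and let $A_q$ shift the factors cyclically by $q$ places.
\end{proof}

Fix a computable function $\ev:(\bQ/\bZ)\times\{0,1,2,\dots\}\to\bQ/\bZ$ such that every finitely supported function has the form $\ev(\theta,\cdot)$. Any two $\bQ/\bZ$-valued measurements $a,b$ then define a table of unitaries
\begin{equation}\label{eq:table}
T_{a,b}(q)=\ee(\ev(a,q))^*\,\ee(\ev(b,q))\,\ee(\ev(a,q)).
\end{equation}
By Lemma \ref{lem:table}, every finite table of finite order unitaries arises in this way after amplification.

\subsection{Proof of Theorem \ref{thm:test}}

Replace the sequence by $X^{(c(k))}\otimes1_k$, where $c$ is computable and takes each value infinitely often. The new terms are direct sums of old ones, and their sizes $n_k$ tend to infinity. For (1), it now suffices to complete an amplification of $X^{(k)}$ with an error that tends to $0$ as $k\to\infty$.

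\textbf{Step 1: Discretization.} For $g\in M_{n_k}$, round the real and imaginary parts of its entries down to multiples of $1/(kn_k)$. Let $[g]$ be the result if its norm is at most $3$, and let $[g]=0$ otherwise. This takes finitely many values. For Gaussian $g$, we have $\|g\|\to2$ in probability and $\bE\|g\|_2^4$ is bounded. Hence $\bE\|[g]-g\|_2^2\to0$ as $k\to\infty$.

For each $k$, number the pairs $([g],1)$, $([g],2)$ and the signed permutations by $0,1,2,\dots$ in a computable way. A table $T$ of unitaries then defines
\begin{equation}\label{eq:Phi}
\Phi(g)=\tfrac32\big(T([g],1)+T([g],2)\big),\qquad\Psi(\omega)=T(\omega).
\end{equation}
Take $X=X^{(k)}$. The expressions \eqref{eq:tests} and the integrand in \eqref{eq:moment} are polynomials, independent of $k$, in $U$ and in $r=2d+11$ entries of $T$. The positions of these entries form a random list. Its probabilities are computable, since they are given by Gaussian measures of explicit polyhedral sets. We can therefore compute integers $2\le M_1<M_2<\cdots$ and lists
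\[
\big(q_1(k,j),\dots,q_r(k,j)\big),\qquad0\le j<M_k,
\]
such that a uniform choice of $j$ reproduces the law of the random list to within $1/k$ in total variation.

\textbf{Step 2: The conditions.} The variables $Z$ consist of the generators of the representations listed below and the auxiliary unitaries from Proposition \ref{prop:ce}. Every requirement on values is imposed through that proposition.
\begin{enumerate}
\item[(R1)] $\sigma$ is a representation of $\Theta_5$ commuting with $U$, and $\sigma(f_{b_0})=1$.
\item[(R2)] $\kappa$ and $\lambda$ are commuting numbers. They commute with $\sigma^0$ and $\sigma^1$ respectively, and $\val\kappa=\val\sigma^0$, $\val\lambda=\val\sigma^1$. Moreover $\val\kappa=1/M_k$ for some $k$. Define $j$ by $\val\lambda\in[j/M_k,(j+1)/M_k)$.
\item[(R3)] $\alpha$ and $\beta$ are numbers, each commuting with $\sigma$, $\kappa$ and $\lambda$.
\item[(R4)] For $s\le r$, the number $\alpha_s$ commutes with $\kappa,\lambda,\alpha$ and has value $\ev(\val\alpha,q_s(k,j))$. The number $\beta_s$ is related to $\beta$ in the same way.
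\item[(R5)] Substitute $T_s=\alpha_s(f_{b_0})^*\beta_s(f_{b_0})\alpha_s(f_{b_0})$, $s\le r$, for the $r$ table entries. Then the expressions \eqref{eq:tests} vanish, and the polynomial in \eqref{eq:moment} has trace $0$.
\end{enumerate}
Let $\cP$ consist of the last polynomial together with $p^*p$ for each of the finitely many relations $p=0$.

\textbf{Step 3: Proof of (1).} Fix $k$. Each contraction $[g]/3$ is the mean of two unitaries. Approximate these to within $1/k$ by unitaries of finite order, and put $T(\omega)=\omega$. With $U=X^{(k)}$, this table has defect tending to $0$, because $\Phi(g)=g$ and $\Psi(\omega)=\omega$ make \eqref{eq:tests} and \eqref{eq:moment} vanish. Write an amplification of the table as $T_{a,b}$, and let $\alpha,\beta$ encode $a,b$.

On a new tensor factor, take a representation $\sigma$ of $\Theta_5$ modulo $M_k$ with $\sigma(f_{b_0})=\ee(1/M_k)$. Conjugation by the transvection $b_1\mapsto b_1+b_0$ shows that $\val\sigma^1$ is uniform on $M_k^{-1}\bZ/\bZ$. Let $\kappa,\lambda,\alpha_s,\beta_s$ encode their prescribed values, and complete the solution by Proposition \ref{prop:ce}(2). All conditions then hold exactly, except for $\sigma(f_{b_0})=1$ and (R5). Their errors tend to $0$ as $k\to\infty$.

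\textbf{Step 4: Proof of (2).} Suppose (2) fails for some $\epsilon$. Counterexamples with $\delta\to0$ give a solution of (R1)--(R5) in a matrix ultraproduct $\cQ$. Take $I_i$, $P_{M,j}$ and $P_M$ as in Lemma \ref{lem:address}. By (R2), $\sum_k\tau(P_{M_k})\to1$. Since $\sigma(f_{b_0})=1$, the index $k$ tends to infinity in probability.

By (R1), (R3) and Lemma \ref{lem:obs}, we may represent $U$, $a=\val\alpha$ and $b=\val\beta$ in $I_i'$. This changes the original representatives of $U$ by $o(1)$. All entries of the table $T=T_{a,b}$ then belong to $I_i'$. By (R4) and Lemma \ref{lem:rules}(1), the unitary $T_s$ is represented by
\[
\sum_{k,j}P_{M_k,j}\,T(q_s(k,j)).
\]
Compress $T$ and $U$ to the range of $P_{M_k}$. Let $\delta_k$ be the defect of \eqref{eq:Phi} for $X^{(k)}$ in this corner. Lemma \ref{lem:address} replaces $j$ in (R5) by a uniform index. By Step 1, the uniform index can in turn be replaced by the Gaussian sampling, at a cost of $O(1/k)$. Hence
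\[
\sum_k\tau(P_{M_k})\,\delta_k\to0 .
\]
Outside corners of total trace $o(1)$, the defects $\delta_k$ are therefore uniformly $o(1)$. Apply Lemma \ref{lem:gauss} in each remaining corner and take the direct sum. This gives the conclusion of (2) with $o(1)$ in place of $\epsilon$, a contradiction. \qed

\section{Amalgamation bases}\label{sec:main}

\begin{theorem}\label{thm:main}
A computable embeddable tracial von Neumann algebra $\cA$ is an amalgamation base if and only if it is amenable. If it is not amenable, it has two embeddable extensions, each generated by $\cA$ and finitely many unitaries, which have no embeddable amalgam over $\cA$.
\end{theorem}

We use two results of Haagerup \cite[\S 2]{Haa}, where norms are those of the minimal tensor product. First, if $\cA$ is not amenable, there are a central projection $z\ne0$ and unitaries $v_1,\dots,v_r$ of $\cA z$ with $\|\sum v_j\otimes\bar v_j\|<r$. Second,
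\begin{equation}\label{eq:CS}
\Big\|\sum x_j\otimes\bar y_j\Big\|^2\le\Big\|\sum x_j\otimes\bar x_j\Big\|\,\Big\|\sum y_j\otimes\bar y_j\Big\|.
\end{equation}

\begin{lemma}\label{lem:sequence}
Let $\cA$ be embeddable, non-amenable and computable, with generators $u=(u_1,u_2,\dots)$. There are $\eta>0$ and $*$-polynomials $a_1,\dots,a_r$ in the first $d$ variables, for some $d$, which are contractive on all unitary tuples and satisfy $\|a_j(u)\|_2^2>6\eta$. There is also a computable sequence of unitary tuples $X^{(k)}$ of length $\max(k,d)$, converging to $u$ in $*$-moments, and of projections $e_k$ of the same size, all with entries in $\bQ[\ii]$, such that
\begin{equation}\label{eq:separate}
\tau(1-e_k)<\eta^2,\qquad\Big\|\frac1r\sum_je_ka_j(X^{(k)})\otimes\overline{a_j(X^{(l)})}\Big\|<3\eta\quad\text{for all }l<k .
\end{equation}
\end{lemma}

\begin{proof}
Take $z$ and $v_j$ as above, and fix a rational $0<\eta<\tau(z)/10$. Replacing the $v_j$ by all their products of a sufficiently large fixed length, we may assume $\|r^{-1}\sum v_j\otimes\bar v_j\|\le\eta^2$.

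By the Kaplansky density theorem, there are polynomials $a_j$ over $\bQ[\ii]$, of norm at most $1$ in the full $C^*$-algebra of the free group, such that $c_j=a_j(u)-v_j$ satisfies $\sum\|c_j\|_2^2<\eta^4$. Then $\|a_j(u)\|_2^2\ge\tau(z)-2\eta^2>6\eta$. Let $e$ be the spectral projection of $\sum c_jc_j^*$ for $[0,\eta^2]$. Then $\tau(1-e)<\eta^2$ and $\|ec_j\|\le\eta$. By \eqref{eq:CS}, for any contractive matrices $y_j$,
\begin{equation}\label{eq:2eta}
\Big\|\frac1r\sum_je\,a_j(u)\otimes\bar y_j\Big\|\le2\eta .
\end{equation}

Suppose that the terms before the $k$th have been chosen. Put $y_j=\bigoplus_{l<k}a_j(X^{(l)})\in M_n$. Embed $\cA$ into some $\cQ$, and represent $u$ and $e$ by unitaries $U_i$ and projections $p_i$. Let $B_i=r^{-1}\sum_jp_ia_j(U_i)\otimes\bar y_j$. By \eqref{eq:2eta}, the spectral subspace of $B_iB_i^*$ for $[5\eta^2,\infty)$ has dimension $o(N_i)$. Since $n$ is fixed, this subspace is contained in $F_i\otimes\bC^n$ with $\dim F_i=o(N_i)$.

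Let $p_i'$ project onto $\operatorname{ran}p_i\cap F_i^\perp$. Then $\|(p_i'\otimes1)B_i\|\le\sqrt5\,\eta$. So for suitable $i$, the pair $(U_i,p_i')$ satisfies \eqref{eq:separate}. We may also arrange that its $*$-moments of degree at most $k$, in the first $k$ variables, differ from those of $u$ by less than $1/k$.

These are finitely many strict inequalities, and unitaries and projections over $\bQ[\ii]$ are dense. Hence a solution over $\bQ[\ii]$ exists. Because the moments of $u$ are computable, each of the inequalities can be confirmed in finite time when it is true. A parallel search through all candidates therefore finds $(X^{(k)},e_k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\cA$ is amenable, then it is hyperfinite \cite{Connes}, and $\cB_1*_\cA\cB_2$ is embeddable whenever $\cB_1$ and $\cB_2$ are \cite[Corollary 4.5]{BDJ}. Assume now that $\cA$ is not amenable, and take the data of Lemma \ref{lem:sequence}.

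\textbf{Step 1: The two extensions.} Apply Theorem \ref{thm:test} to the first $d$ entries of the $X^{(k)}$ with $k$ odd, obtaining $\cP_1$. For each odd $k$, complete an amplification of $X^{(k)}$ so that the conditions hold to within $1/k$. In the ultraproduct, the amplified tuples have the $*$-moments of $u$, so they define an embedding of $\cA$. Let $\cB_1$ be generated by this copy of $\cA$ and the limit $Z^1$ of the completions. Then $\tau(p(u,Z^1))=0$ for $p\in\cP_1$. Define $\cP_2$ and $\cB_2$ in the same way from the even $k$.

\textbf{Step 2: Consequences of an amalgam.} Suppose that $\cB_1$ and $\cB_2$ embed into some $\cQ$ by maps that agree on $\cA$. Represent the common image of $(u_1,\dots,u_d)$ by unitaries $U\in U(N)^d$, suppressing the index $i$. By Theorem \ref{thm:test}(2), there are a direct sum $X$ of odd terms, a direct sum $Y$ of even terms, and partial isometries $J,J'$ such that
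\[
U=JXJ^*+o(1)=J'YJ'^*+o(1)
\]
in $2$-norm. The sizes of $X$ and $Y$ are $(1+o(1))N$, and $J,J'$ have kernels and cokernels of dimension $o(N)$. The same approximations therefore hold for the $a_j(U)$. With the contraction $S=J^*J'$, we get
\begin{equation}\label{eq:large}
\frac1{rN}\sum_j\Tr\big(a_j(X)\,S\,a_j(Y)^*S^*\big)\to\frac1r\sum_j\|a_j(u)\|_2^2>6\eta .
\end{equation}

\textbf{Step 3: Separation.} Split $S$ into blocks according to the individual summands of $X$ and $Y$. The trace in \eqref{eq:large} splits accordingly. Let $\xi$ be the block between a copy of $X^{(k)}$ and a copy of $X^{(l)}$. Then $k\neq l$, because their parities differ. Write $\|\cdot\|_{\rm HS}$ for the unnormalized Hilbert--Schmidt norm. If $k>l$, then \eqref{eq:separate} gives
\[
\Big|\frac1r\sum_j\Tr\big(a_j(X^{(k)})\,\xi\,a_j(X^{(l)})^*\xi^*\big)\Big|\le3\eta\|\xi\|_{\rm HS}^2+\|\xi\|_{\rm HS}\,\|(1-e_k)\xi\|_{\rm HS}.
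\]
If $k<l$, taking adjoints gives the same bound with $\xi(1-e_l)$ in the last factor.

Let $e$ and $e'$ be the direct sums of the projections belonging to $X$ and $Y$. Summing over the blocks and using the Cauchy--Schwarz inequality, the left side of \eqref{eq:large} has modulus at most
\[
\frac1N\Big(3\eta\|S\|_{\rm HS}^2+\|S\|_{\rm HS}\big(\|(1-e)S\|_{\rm HS}+\|S(1-e')\|_{\rm HS}\big)\Big)\le5\eta+o(1).
\]
This contradicts \eqref{eq:large}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Group von Neumann algebras}

If a finitely generated group $G$ has solvable word problem, then $L(G)$ is computable, because the trace of a word is $1$ or $0$ according to whether the word is trivial. Also $L(G)$ is amenable exactly when $G$ is.

\begin{corollary}
Let $G$ be a finitely generated hyperlinear group with solvable word problem. Then $L(G)$ is an amalgamation base if and only if $G$ is amenable.
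\end{corollary}

This includes $L(\bF_n)$ for $n\ge2$ and $L(\SL_3(\bZ))$, and it answers \cite[Question 4.4]{FGHS}. Every embeddable algebra is contained in an embeddable $\mathrm{II}_1$ factor. Enlarging the two extensions, we see that amalgamation also fails within the class of embeddable $\mathrm{II}_1$ factors.

\subsection{Existentially closed factors}

An embeddable algebra $\cA$ is \emph{existentially closed} if every embeddable extension embeds into an ultrapower of $\cA$ by a map extending the diagonal embedding. By \cite{FGHS}, such algebras are $\mathrm{II}_1$ factors and amalgamation bases. The hyperfinite factor $\cR$ is one of them, and every embeddable algebra is contained in one.

\begin{corollary}
Up to isomorphism, $\cR$ is the only computable existentially closed embeddable algebra.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, such an algebra is an amenable $\mathrm{II}_1$ factor. It is therefore isomorphic to $\cR$ by \cite{Connes}. Conversely, the Pauli matrices in the tensor factors of $\cR=\bigotimes M_2$ show that $\cR$ is computable.
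\end{proof}

An existentially closed embeddable factor containing $L(\bF_2)$ is a non-amenable amalgamation base. So the computability hypothesis in Theorem \ref{thm:main} cannot be removed.

\subsection{Wasserstein distance with embeddable couplings}

Let $\mu,\nu$ be the laws of bounded self-adjoint tuples of equal length in embeddable algebras. Define $d_{\rm emb}(\mu,\nu)$ as the infimum of $\|x-x'\|_2$ over tuples $x,x'$ with these laws in a common embeddable algebra. Equivalently, it is the smallest limiting distance between matrix models of the two laws. Gangbo--Jekel--Nam--Shlyakhtenko \cite{GJNS} showed that it can exceed the Biane--Voiculescu distance. In fact it is not a metric.

\begin{corollary}
Let $x$ be a finite self-adjoint tuple generating a computable, embeddable, non-amenable algebra, such as a free semicircular pair. Let $\mu$ be the law of $(x,0,\dots,0)$, with sufficiently many zeros. There are embeddable laws $\mu_t^1,\mu_t^2$, for $t>0$, such that
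\[
\lim_{t\to0}d_{\rm emb}(\mu,\mu_t^1)=\lim_{t\to0}d_{\rm emb}(\mu,\mu_t^2)=0,\qquad\inf_{t>0}d_{\rm emb}(\mu_t^1,\mu_t^2)>0 .
\]
\end{corollary}

\begin{proof}
Write the extensions from Theorem \ref{thm:main} as $\cB_s=\mathrm W^*(x,y^s)$, where $y^1,y^2$ are self-adjoint tuples of equal finite length. Let $\mu_t^s$ be the law of $(x,ty^s)$. Then $d_{\rm emb}(\mu,\mu_t^s)\le t\|y^s\|_2$.

An embeddable coupling of $\mu_t^1$ and $\mu_t^2$ embeds $\cB_1$ and $\cB_2$ into a common embeddable algebra. If the two images of $x$ could be made arbitrarily close, an ultraproduct of such couplings would contain an embeddable amalgam over $\mathrm W^*(x)$. No such amalgam exists.
\end{proof}

\appendix

\section{Existence of lifts}\label{app}

\subsection{Approximate eigenfunctions}

Let $\Lambda$ act by trace-preserving automorphisms on an abelian tracial von Neumann algebra $\cD$, possibly non-separable. For $u\in U(\cD)$ and $a\in V$, put $\partial_au=(t_a\cdot u)u^*$. Let $\cE$ be the group of $H$-invariant unitaries $u$ for which every $\partial_au$ is $t_V$-invariant. With $g$ running over a finite generating set of $H$, define
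\[
\delta(u)=\sum_g\|g\cdot u-u\|_2+\sum_{j=0}^n\|t_{b_j}\cdot\partial_{b_1}u-\partial_{b_1}u\|_2 .
\]

\begin{lemma}\label{lem:eigen}
Every $u\in U(\cD)$ is within $C\delta(u)$ of an element of $\cE$, where $C$ depends only on the group and the chosen generators.
\end{lemma}

\begin{proof}
Put $\delta=\delta(u)$. Passing to the algebra generated by the orbit of $u$, we may assume that $\Lambda$ acts on a standard probability space. By property (T) of $H$, the function $u$ is within $O(\delta)$ of an $H$-invariant function. Taking the polar part of that function, extended by $1$ where it vanishes, we may assume that $u$ is $H$-invariant.

Now $\partial_{b_1}u$ is $H_1$-invariant and is moved by $O(\delta)$ under the generators of $t_V$. By property (T) of $t_V\rtimes H_1$, it is within $O(\delta)$ of the algebra $\cD^V$ of $t_V$-invariant functions. Applying $H$, the same bound holds for $\partial_au$ whenever the last $n$ coordinates of $a$ form a primitive vector. Every element of $V$ is a sum of two such vectors, and $\partial_{a+b}u=(t_a\cdot\partial_bu)\,\partial_au$. Hence
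\[
\|E_{\cD^V}(\partial_au)\|_2^2\ge1-O(\delta^2)\qquad\text{uniformly in }a\in V .
\]

Decompose the space into $t_V$-ergodic components $y$. Let $\nu_y$ be the spectral measure of $u$ on the component $y$, and let $m_y$ be its largest atomic mass. The function $E_{\cD^V}(\partial_au)$ equals $\widehat{\nu_y}(a)$. Averaging over $a$ and applying Wiener's lemma, we obtain
\[
\int m_y\,dy\ge\int\sum_\gamma\nu_y(\{\gamma\})^2\,dy\ge1-O(\delta^2).
\]
Where $m_y>\frac12$, let $u'$ be the normalized projection of $u$ onto the eigenspace of the unique largest atom. It is unimodular by ergodicity. Elsewhere put $u'=1$. On each component, $\|u-u'\|_2^2\le8(1-m_y)$ and every $\partial_au'$ is constant. The construction involves no choices, and $H$ normalizes $t_V$ and fixes $u$. Hence $H$ fixes $u'$, and $u'\in\cE$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lift}}

In the first three steps we assume that $\sigma(\Theta_n)'=\bC$.

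\textbf{Step 1: A discrete group of eigenfunctions.} Let $\cD$ be the center of $\sigma(\Delta)'$. By Theorem \ref{thm:ALT} and \eqref{eq:internal}, $\cD=[D_i]$ with $D_i$ abelian. It contains $\sigma(f_W)$. The group $\Lambda$ acts on it by conjugation and fixes only the scalars. The group $\cE$ of this action contains $u_0=\sigma(f_{b_*})$.

Suppose $u\in\cE$ and $\tau(u)\ne0$. The function $E_{\cD^V}(u)$ is $\Lambda$-invariant, so it equals $\tau(u)$. Applying $E_{\cD^V}$ to $t_a\cdot u=(\partial_au)u$ gives $\partial_au=1$. So $u$ is a scalar. It follows that any two elements of $\cE$ are proportional or orthogonal.

Define $\delta_i$ on $U(D_i)$ by the formula for $\delta$, using unitary representatives of the $\sigma(g)$. Fix $\epsilon>0$. For $\cU$-almost all $i$, every $u\in U(D_i)$ is within $C\delta_i(u)+\epsilon$ of some $u'\in U(D_i)$ with $\delta_i(u')\le\epsilon$. Indeed, a sequence of counterexamples would contradict Lemma \ref{lem:eigen}. The same statement therefore holds with a suitable sequence $\epsilon_i\to0$ in place of $\epsilon$.

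Put $\cE_i=\{u\in U(D_i):\delta_i(u)\le\epsilon_i\}$. Then $\cE$ is exactly the ultraproduct of the sets $\cE_i$. Consequently, uniformly in $u,u'\in\cE_i$, the element $u^*u'$ is within $o(1)$ of $\cE_i$, and $|\tau(u^*u')|$ is either $o(1)$ or $1-o(1)$. For almost all $i$, the condition $|\tau(u^*u')|>\frac12$ is thus an equivalence relation. Multiplication makes its classes into an abelian group $K_i$, which is finite by compactness.

\textbf{Step 2: Control of all powers.} Choose representatives $s_k\in\cE_i$ for $k\in K_i$. There are unimodular scalars $c(k,l)$ such that $\|s_ks_l-c(k,l)s_{k+l}\|_2=o(1)$ uniformly. View $D_i$ as the functions on a finite probability space. There is a point $x_0$ at which the mean square over $k,l$ of this difference is $o(1)$. Dividing each $s_k$ by $s_k(x_0)$, we arrange that
\[
\bE_{k,l}\|s_ks_l-s_{k+l}\|_2^2=o(1).
\]

We now use the Fourier analysis of the Blum--Luby--Rubinfeld test \cite{BLR,BCHKS}. For a fixed point $x$, let $\hat s$ be the Fourier transform of $k\mapsto s_k(x)$. Then
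\[
\operatorname{Re}\bE_{k,l}\,s_k(x)s_l(x)\overline{s_{k+l}(x)}=\sum_\gamma|\hat s(\gamma)|^2\operatorname{Re}\hat s(\gamma)\le\max_\gamma\operatorname{Re}\hat s(\gamma).
\]
Choosing a maximizing character at each $x$ gives a homomorphism $h:K_i\to U(D_i)$ with $\bE_k\|h_k-s_k\|_2^2=o(1)$. For every $k$ there is an $l$ such that both $h_l-s_l$ and $h_{k+l}-s_{k+l}$ are $o(1)$. So $h_k=h_{k+l}h_l^*$ is within $o(1)$ of a scalar multiple of $s_k$, uniformly in $k$.

It follows that $u_0$ has a representative $v_i$ which is a unimodular multiple of some $h_k$. For this representative,
\[
u(m):=[v_i^{m_i}]\in\cE\qquad\text{for every integer sequence }m=(m_i).
\]

\textbf{Step 3: The lift.} For $u\in\cE$, the formula $F_u(jb_*+a)=u^j\,\partial_au$ defines a $\Lambda$-equivariant homomorphism $W\to U(\cD)$. We have $F_{u_0}(w)=\sigma(f_w)$.

Let $\chi(b_*)$ be the $\bR/\bZ$-valued spectral observable of $(v_i)$. Its conjugates under $\Lambda$ lie in $\cD$, so they have representatives in $D_i$ by Lemma \ref{lem:obs}. Put $\chi(b_j)=t_{b_j}\cdot\chi(b_*)-\chi(b_*)$ for $0\le j\le n$. This defines a $\widehat W$-valued observable such that
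\[
\ee(\chi(mw))=F_{u(m)}(w)
\]
for every integer sequence $m$. The identity holds by definition when $w$ is a basis vector, and then for every fixed $w\in W$ by additivity. Taking $m=1$ gives (L1). Equivariance of $F_{u(m)}$ gives (L2) for the sequences $mw$. Every sequence in $W$ is a sum of $n+2$ sequences of this form, so (L2) holds in general.

\textbf{Step 4: The general case.} We decompose into matrix blocks, as in the proof of \cite[Theorem 2.2]{AT}. By Theorem \ref{thm:ALT} and \eqref{eq:internal}, $\sigma(\Theta_n)''=[I_i]$. Choose representatives in $U(I_i)$ for the generators $g$ of a finite presentation of $\Theta_n$. The elements of $[I_i]$ commuting with $\sigma$ form its center. So property (T) gives a constant $L$ with
\[
\|x-E_{[Z(I_i)]}x\|_2^2\le L\sum_g\|[\sigma(g),x]\|_2^2\qquad(x\in[I_i]).
\]
For each simple summand of $I_i$, with its normalized trace, consider the maximum over contractions $x$ of
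\[
\|x-\tau(x)\|_2^2-L\sum_g\|[\sigma(g),x]\|_2^2 ,
\]
and add to it the squared errors of the defining relations. These quantities are nonnegative. Choosing maximizers in all summands simultaneously shows that their weighted average tends to $0$. They are therefore uniformly $o(1)$ on a family of \emph{good} summands of total trace $1-o(1)$.

Any sequence of good summands yields a homomorphism of $\Theta_n$ into a matrix ultraproduct with trivial commutant. By Steps 1--3, it has a lift. In each summand, measure the error of a $\widehat W$-valued measurement by the squared $2$-norms in (L1) and by $\dis$ in (L2), summed over generators. The infimum of this error tends to $0$ uniformly over the good summands, since otherwise the worst summands would form a sequence without a lift. Take nearly optimal measurements in the good summands and arbitrary ones in the others. Their direct sum is a lift represented in $I_i$. \qed

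\end{document}
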